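\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Gr}{{\rm Gr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title[Einstein rigidity of the complex Grassmannians]{The Einstein rigidity of the complex Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
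We prove that the symmetric metric on the Grassmannian of $k$-planes in $\C^n$ is isolated in the moduli space of Einstein metrics for all $k$ and $n$. For $2\le k\le n-2$ this was known when $n$ is odd. When $n$ is even, some infinitesimal deformations are unobstructed to second order. We extend them to balanced Hermitian metrics, and we determine the next obstruction in closed form. It follows that all simply connected irreducible compact symmetric spaces of equal rank are rigid.
\end{abstract}
\maketitle

\section{Introduction}

An Einstein metric on a closed manifold is called {\em rigid} if every Einstein metric sufficiently $C^\infty$-close to it is isometric to it up to scale. This holds whenever there are no infinitesimal Einstein deformations \cite[Chapter 12]{Besse}. By Koiso \cite{Ko80}, \cite{Ko82}, as completed by Gasqui and Goldschmidt (see \cite{GG}, \cite{HSS1}), the simply connected irreducible compact symmetric spaces which do admit such deformations are
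\begin{equation}\label{eq:list}
\begin{gathered}
SU(n),\quad SU(n)/SO(n),\quad SU(2n)/Sp(n)\quad(n\ge3),\qquad E_6/F_4,\\
\Gr_k(\C^n)\quad(2\le k\le n-2).
\end{gathered}
\end{equation}
Whether these spaces are rigid is a problem going back to Koiso's work; we refer to \cite{SS} for a survey.

Progress so far has come from the second order obstruction of \cite{Ko82}. It was used for $SU(n)$ with $n$ odd by Batat, Hall, Murphy and Waldron \cite{BHMW}, and for the next two families in \cite{HSS2}. Nagy and Semmelmann \cite{NS} expressed it through the Fr\"olicher-Nijenhuis bracket and proved that $\Gr_2(\C^n)$ is rigid for odd $n$. Hall, Schwahn and Semmelmann \cite{HSS1} extended this to all $k$, again for odd $n$. For even $n$ the second order obstruction vanishes on a nontrivial cone, and to our knowledge rigidity has remained open, already for $\Gr_2(\C^4)$. The third order equation has been studied by Nagy \cite{Nagy} for K\"ahler-Einstein metrics of negative scalar curvature.

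The purpose of this paper is to settle the problem for the Grassmannians.

\begin{theorem}\label{thm:rigid}
The symmetric metric on $\Gr_k(\C^n)$ is rigid for all $k$ and $n$.
\end{theorem}

\begin{corollary}\label{cor:rigid}
Every simply connected irreducible compact symmetric space $G/H$ with ${\rm rank}\,G={\rm rank}\,H$ is rigid. This includes all irreducible compact Hermitian symmetric spaces and all Wolf spaces.
\end{corollary}

We do not treat the other spaces in (\ref{eq:list}). Theorem \ref{thm:rigid} will follow from a more precise statement. Let $2\le k\le n-2$ and put
\begin{equation}\label{eq:const}
\begin{gathered}
l:=n-k,\quad N:=kl,\quad K:=k^2-1,\quad L:=l^2-1,\quad m:=\frac N{n^2-1},\\
\eta:=\frac l{N-1},\quad c:=\frac{k-l}{N-1},\quad e:=1+c(k-l).
\end{gathered}
\end{equation}
The infinitesimal deformations are parametrized by trace free Hermitian $n\times n$ matrices $X$. Nearby Einstein metrics give critical points of the {\em reduced Einstein-Hilbert functional} $\Vv(X)$, defined in Section \ref{subs:red}.

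\begin{theorem}\label{thm:V}
Let $2\le k\le n-2$. With the normalizations of Section \ref{sec:gr}, the following hold.
\begin{enumerate}
\item There is a homogeneous quartic polynomial $\Vv_4$ such that
\[
\Vv(X)=\frac{mKL(1-c^2)}{3(n^2-4)}\,\tr X^3+\Vv_4(X)+O(|X|^5).
\]
\item If $X^2=1$, then
\begin{equation}\label{eq:V4}
\Vv_4(X)=\frac{mnKL}{4(n^2-9)}\Big(2-4c^2-\frac{5(1-c^2)^2}{e+3}\Big)>0.
\end{equation}
\end{enumerate}
\end{theorem}

The first part recovers the result of \cite{HSS1}; the second is new. Passing to the next order along the degenerate directions of $\tr X^3$ is the strategy by which Li and Zhang \cite{LZ} proved the rigidity of complex projective spaces among Ricci shrinkers.

The infinitesimal deformations can be described by the construction of Kawai, L\^e and Schwachh\"ofer \cite{KLS}, see also Verbitsky \cite{Ve}. It attaches to a parallel form $\Psi$ of even degree a derivation $\Ll_\Psi$ which anticommutes with $d$ and $d^\ast$. Besides its K\"ahler form $\omega$, the Grassmannian carries a parallel $4$-form $\Psi$ which is not a multiple of $\omega^2$. For a first eigenfunction $f$, the form $\Ll_\omega^\ast\Ll_\Psi f$ is a coclosed eigenform. It therefore solves the linearized Einstein equation, and it also defines a family of balanced metrics in the sense of Michelsohn \cite{Mi}, by perturbing $\omega^{N-1}$ linearly as in \cite{FWW}. On this family the Einstein-Hilbert functional has a closed expression, which makes the fourth order accessible.

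Section \ref{sec:pre} recalls the reduced functional and the derivations $\Ll_\Psi$, and computes the variations of the Einstein-Hilbert functional on Hermitian metrics. In Section \ref{sec:gr} we construct the balanced family and find the cubic term. The quartic term is determined in Section \ref{sec:four}, and rigidity is deduced in Section \ref{sec:rigid}. The required integrals are collected in the appendix.

\section{Preliminaries}\label{sec:pre}

Throughout, $(M,g_0)$ is a closed Einstein manifold of dimension $2N\ge4$ with ${\rm Ric}=ng_0$, $n>0$. We write $\av{\cdot}$ for the mean value with respect to $g_0$.

\subsection{The reduced functional}\label{subs:red}
The critical points of
\[
\Ee(g):=\frac1{{\rm Vol}(g_0)}\int_M\big(\tfrac12{\rm scal}_g-n(N-1)\big)\,dv_g
\]
are the metrics with ${\rm Ric}_g=ng$. We use the following standard facts (\cite[Chapters 4 and 12]{Besse}, \cite{Ko83}). Every metric near $g_0$ is isometric to a nearby metric in the slice $g_0+\ker\delta$, where $\delta$ is the divergence of $g_0$. On $\ker\delta$, the Hessian of $\Ee$ is Fredholm between the usual H\"older spaces, and its kernel is the space $\Ii$ of infinitesimal Einstein deformations.

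Let $\Ii^\perp$ be the orthogonal complement of $\Ii$ in $\ker\delta$. By the implicit function theorem, for small $\psi\in\Ii$ there is a unique small $\Phi(\psi)\in\Ii^\perp$ such that $d\Ee$ vanishes on $\Ii^\perp$ at $g_0+\psi+\Phi(\psi)$. Put
\[
\Vv(\psi):=\Ee(g_0+\psi+\Phi(\psi))-\Ee(g_0).
\]
This function is smooth, invariant under the isometry group, and $O(|\psi|^3)$. Every critical point of $\Ee$ in the slice near $g_0$ equals $g_0+\psi+\Phi(\psi)$ for a critical point $\psi$ of $\Vv$. Hence $g_0$ is rigid if $0$ is an isolated critical point of $\Vv$.

\begin{lemma}\label{lem:curve}
Let $g_\ep$ be a smooth curve of metrics through $g_0$ along which the gradient of $\Ee$ is $O(\ep^r)$, where $r\in\{2,3\}$. Let $\psi$ be the orthogonal projection of $\dot g_0$ onto $\Ii$. Then there are $\psi_\ep=\ep\psi+O(\ep^2)$ in $\Ii$ with
\[
\Ee(g_\ep)-\Ee(g_0)=\Vv(\psi_\ep)+O(\ep^{2r}).
\]
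\end{lemma}

\begin{proof}
Every symmetric tensor is the sum of an element of $\ker\delta$ and a Lie derivative of $g_0$. Applying this order by order, we pull back $g_\ep$ by diffeomorphisms so that it lies in the slice up to $O(\ep^6)$. This does not change $\psi$. Write $g_\ep=g_0+\psi_\ep+\Phi(\psi_\ep)+\rho_\ep+O(\ep^6)$ with $\rho_\ep\in\Ii^\perp$. The $\Ii^\perp$-component of the gradient vanishes for $\rho=0$, and its derivative in $\rho$ is invertible. Thus $\rho_\ep=O(\ep^r)$, and omitting $\rho_\ep$ changes $\Ee$ by $O(\ep^{2r})$.
\end{proof}

\subsection{Derivations attached to parallel forms}
Let $\Psi$ be a parallel form of even degree, and let $(e_i)$ be an orthonormal frame. The Nijenhuis-Lie derivative along the contraction of $\Psi$ with the metric is $\Ll_\Psi=\sum_i(\imath_{e_i}\Psi)\wedge\nabla_{e_i}$. By \cite[Section 2.4]{KLS},
\begin{equation}\label{eq:comm}
\Ll_\Psi d=-d\Ll_\Psi,\qquad \Ll_\Psi d^\ast=-d^\ast\Ll_\Psi,\qquad \Ll_\Psi\triangle=\triangle\Ll_\Psi .
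\end{equation}
From now on $g_0$ is K\"ahler with K\"ahler form $\omega$, and $\Box:=\frac12\triangle$. Recall that $\Box$ commutes with parallel bundle maps.

\begin{lemma}\label{lem:FN}
Let $\Psi$ be a real parallel $(2,2)$-form and $f$ a real function with $\Box f=\lambda f$. Then $a:=\Ll_\omega^\ast\Ll_\Psi f$ satisfies $d^\ast a=0$ and $\Box a=\lambda a$. Up to a universal nonzero factor, $a$ is the contraction of $\Psi$ with $i\ddb f$.
\end{lemma}

\begin{proof}
By (\ref{eq:comm}) and its adjoint, both $\Ll_\Psi$ and $\Ll_\omega^\ast$ anticommute with $d^\ast$ and commute with $\Box$. This gives the first assertion. As $\Ll_\omega^\ast=-\sum\imath_{Je_i}\nabla_{e_i}$, we have $a=-\sum\nabla^2f(e_i,e_j)\,\imath_{Je_i}\imath_{e_j}\Psi$. Only the $J$-invariant part of $\nabla^2f$ contributes to this sum.
\end{proof}

\subsection{Hermitian metrics}
The letters $U,V,W$ denote $(1,0)$-vectors, $(U,V)$ is their Hermitian product, and $\sum_U$ runs over a unitary frame. We identify real $(1,1)$-forms and $J$-invariant symmetric tensors with Hermitian endomorphisms $\chi$ of $T^{1,0}M$, so that $\omega$ corresponds to $1$. For such $\chi$ and a real function $\phi$, let $\|\chi\|^2:=\av{\tr\chi^2}$, $\|\phi\|^2:=\av{\phi^2}$, and
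\[
\dv\chi:=\sum_U(\nabla_{\bar U}\chi)U,\quad \grad\phi:=\sum_U(\nabla_{\bar U}\phi)U,\quad (\ddb\phi)W:=\nabla_W\grad\phi .
\]
Then $d^\ast\chi=0$ iff $\dv\chi=0$. Moreover, $\tr\ddb\phi=-\Box\phi$, $\dv\ddb\phi=-\grad\Box\phi$, and $\av{\tr\chi\,\ddb\phi}=-\av{(\dv\chi,\grad\phi)}$.

A Hermitian metric is a positive endomorphism $h$. Put
\[
v:=\log\det h,\qquad Z:=e^vh^{-1},\qquad T(U,W):=(\nabla_Uh)W-(\nabla_Wh)U .
\]
We use $Z$ as the coordinate on the space of Hermitian metrics; note that $\det Z=e^{(N-1)v}$. If $F$ is the fundamental form of $h$, then $Z$ corresponds to $\ast F^{N-1}/(N-1)!$. Thus $h$ is {\em balanced}, i.e., $dF^{N-1}=0$, iff $\dv Z=0$. Equivalently, $W\mapsto h^{-1}T(U,W)$ is trace free for all $U$.

Gauduchon's formula \cite{Ga} states that $\int{\rm scal}=\int(2s_C-\frac12|dF|^2)$, where $s_C$ is the trace of the Chern-Ricci form. This form is $n-\ddb v$, and $|dF|^2=|T|_h^2$, where the norm of $T$ is summed over all ordered pairs $(U,W)$. Hence
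\begin{equation}\label{eq:E}
\Ee(h)=\av{\,n\tr Z-\tr(Z\,\ddb v)-n(N-1)e^v-\tfrac14|T|_h^2e^v\,}.
\end{equation}
Define $\Gamma=\Gamma(h)$ by $d\Ee(\dot Z)=\av{\tr\Gamma\dot Z}$, and let $\Hh$ be the linearization of $\Gamma$ at $Z=1$.

\begin{lemma}\label{lem:hess}
\begin{enumerate}
\item If $\zeta=\tr\chi-\chi$ and $\dv\zeta=\grad q$ for a real function $q$, then $\Hh\zeta=(\Box-n)\chi-\ddb q$.
\item Let $\Box\Sigma=\lambda\Sigma$ with $\mu:=\lambda-n\ne0$, and let $\dv\Sigma=\grad u$ with $u$ real and $\Box u=\lambda u$. Put $q:=(u-\tr\Sigma)/\mu$, $\chi:=(\ddb q-\Sigma)/\mu$ and $\zeta:=\tr\chi-\chi$. Then $\Hh\zeta=-\Sigma$ and
\begin{equation}\label{eq:exch}
\tfrac12\av{\tr\Sigma\zeta}=\frac1{2\mu}\Big(\|\Sigma\|^2-\|\tr\Sigma\|^2+\frac\lambda\mu\|u-\tr\Sigma\|^2\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=1+\zeta$. To first order, $h=1+\chi$ and $v=t:=\tr\chi=\tr\zeta/(N-1)$. The quadratic parts of the last three terms of (\ref{eq:E}) are
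\[
\av{(\dv\zeta,\grad t)},\qquad \tfrac n2\big(\|\zeta\|^2-(N-1)\|t\|^2\big),\qquad
-\tfrac12\big(\av{\tr\chi\Box\chi}-\|\dv\chi\|^2\big),
\]
the last one by $\Box=\p^\ast\p+\p\p^\ast$. Since $\chi=t-\zeta$, their sum is
\[
\tfrac12\av{\tr\zeta(\Box-n)\chi}+\tfrac12\|\dv\zeta\|^2 .
\]
This implies (1). In (2) we have $\dv\zeta=\grad\tr\chi-\dv\chi=\grad q$, so $\Hh\zeta=-\Sigma$ by (1). Finally, (\ref{eq:exch}) follows from $\av{\tr\Sigma\,\ddb q}=-\lambda\av{uq}$.
\end{proof}

Let $P(U,W):=e^vh^{-1}T(h^{-1}U,h^{-1}W)$, and let $\dv P$ be the Hermitian part of $W\mapsto\sum_U(\nabla_{\bar U}P)(U,W)$. Define Hermitian forms by
\[
(Q_1U,U):=\sum_W|T(U,W)|^2,\qquad (Q_2V,V):=\sum_{U,W}|(T(U,W),V)|^2,
\]
where all contractions on the right hand sides are made with $h$.

\begin{lemma}\label{lem:grad}
If $h$ is balanced, then
\begin{equation}\label{eq:grad}
-\Gamma=n(h-1)+\ddb v+e^{-v}h(\dv P)h+\tfrac12Q_1+\tfrac14Q_2 .
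\end{equation}
\end{lemma}

\begin{proof}
We have $(N-1)e^v\dot v=\tr h\dot Z$, and $\av{\tr Z\,\ddb\dot v}=0$ as $\dv Z=0$. So the first three terms of (\ref{eq:E}) contribute $n(1-h)-\ddb v$ to $\Gamma$. Integrating by parts, the last term has variation $\av{e^v\tr(h^{-1}\dot hh^{-1}R)}$ with
\[
R=e^{-v}h(\dv P)h+\tfrac12Q_1+\tfrac14Q_2-\tfrac14|T|_h^2\,h .
\]
As $h^{-1}T$ is trace free, replacing $h$ by $e^\phi h$ multiplies $|T|_h^2e^v$ by $e^{(N-1)\phi}$, up to terms quadratic in $d\phi$. Therefore $\tr h^{-1}R=-\frac14(N-1)|T|_h^2$. Since $\dot Z=e^v(\tr(h^{-1}\dot h)h^{-1}-h^{-1}\dot hh^{-1})$, the last term contributes $-\frac14|T|_h^2h-R$ to $\Gamma$.
\end{proof}

\section{A family of balanced metrics on the Grassmannian}\label{sec:gr}

Let $M=\Gr_k(\C^n)$ with $2\le k\le n-2$. From (\ref{eq:const}) we note that
\[
\eta K=k+c,\qquad kl\eta=l+\eta,\qquad |c|\le\tfrac12,\qquad e\ge1 .
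\]
Let $S$ be the tautological bundle, so that $T^{1,0}M={\rm Hom}(S,S^\perp)$. The symmetric metric $(U,V):=\tr V^\ast U$ has ${\rm Ric}=ng_0$. We use the result of Koiso and of Gasqui and Goldschmidt that $\Ii\cong\mathfrak{su}(n)$ as an $SU(n)$-module (\cite{Ko80}, \cite{GG}; see also \cite{HSS1}).

Decompose a trace free Hermitian matrix with respect to $S\oplus S^\perp$ as
\[
X=\begin{pmatrix}A&B^\ast\\B&D\end{pmatrix},
\]
and put $f:=\tr A=-\tr D$, $p:=\tr A^2$ and $b:=\tr B^\ast B$. Differentiating along one-parameter subgroups gives
\begin{equation}\label{eq:nabla}
\begin{aligned}
\nabla_UA&=B^\ast U,&\nabla_UD&=-UB^\ast,&\nabla_UB&=DU-UA,&\nabla_UB^\ast&=0,\\
\nabla_{\bar U}A&=U^\ast B,&\nabla_{\bar U}D&=-BU^\ast,&\nabla_{\bar U}B^\ast&=U^\ast D-AU^\ast,&\nabla_{\bar U}B&=0.
\end{aligned}
\end{equation}
Sums over frames are evaluated by
\begin{equation}\label{eq:sums}
\sum_UUCU^\ast=\tr C,\qquad\sum_UU^\ast C'U=\tr C',\qquad\sum_U\tr(U^\ast B)\,U=B
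\end{equation}
for $C\in{\rm End}(S)$ and $C'\in{\rm End}(S^\perp)$. We let $C$ act on $T^{1,0}M$ by $W\mapsto WC$ and $C'$ by $W\mapsto C'W$, but $\tr C$ and $\tr C'$ always denote their traces on $S$ and $S^\perp$. Thus $\p f(U)=\tr B^\ast U$, $\grad f=B$, $\ddb f=D-A$ and $\Box f=nf$.

Consider the parallel $(2,2)$-form
\begin{align*}
\Psi(U,\bar V,U',\bar V'):={}&k\big((U,V)(U',V')-(U,V')(U',V)\big)\\
&-\tr(V^\ast UV'^\ast U')+\tr(V'^\ast UV^\ast U').
\end{align*}
Its contraction with $\ddb f$ is $k(-nf-D+A)+(lA+kD)=n(A-kf)$. By Lemma \ref{lem:FN},
\begin{equation}\label{eq:a}
a:=A-kf\quad\mbox{satisfies}\quad\dv a=0,\quad\Box a=na .
\end{equation}
Let $h_\ep$ be the Hermitian metric for which $Z$ is given by $Y:=1-\ep a\in{\rm End}(S)$. Explicitly,
\[
e^v=(\det Y)^\eta,\qquad h_\ep W=e^vWY^{-1},\qquad \dot h_0=A+cf .
\]
By (\ref{eq:a}), $h_\ep$ is balanced for all small $\ep$. By (\ref{eq:a}) and Lemma \ref{lem:hess}(1), $\Hh a=0$, so that $\Gamma(h_\ep)=O(\ep^2)$. We associate to $X$ the projection of $\dot h_0$ onto $\Ii$.

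\begin{proposition}\label{prop:exact}
We have
\begin{equation}\label{eq:exact}
\Ee(h_\ep)=nN-n(N-1)\av{(\det Y)^\eta}-\tfrac12\ep^2\av G,
\end{equation}
where
\begin{align*}
G={}&lk^2\big(\tr Y^{-2}-\eta(\tr Y^{-1})^2\big)\tr(B^\ast BY)+2(n+\eta)\,b\tr Y^{-1}\\
&-(N+1+k^2+l\eta)\tr(B^\ast BY^{-1}).
\end{align*}
\end{proposition}

\begin{proof}
In (\ref{eq:E}), the first term has mean $nN$ as $\av f=0$, and the second has mean zero as $\dv Z=0$. It remains to show that $|T|_h^2e^v=2\ep^2G$. Put $C_U:=\nabla_Ua=B^\ast U-k\,\p f(U)$. Then $\p v(U)=-\ep\eta\tr Y^{-1}C_U$, and
\begin{equation}\label{eq:T}
h^{-1}T(U,W)=\p v(U)W-\p v(W)U+\ep\big(WY^{-1}C_U-UY^{-1}C_W\big).
\end{equation}
The left hand side is trace free, hence $h$-orthogonal to $\p v(U)W-\p v(W)U$. So $|T|_h^2$ is the squared norm of the last term of (\ref{eq:T}) minus $2(N-1)|\p v|_h^2$.

Diagonalize $Y$ at a point, let $U,W$ run over the matrix units, and define $y_U$ by $UY=y_UU$. All powers of $e^v$ cancel, and $|T|_h^2e^v=2\ep^2(I_1-I_2-l\eta I_3)$ with
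\begin{align*}
I_1&=\sum y_Uy_W|WY^{-1}C_UY^{-1/2}|^2\\
&=lk^2\tr(B^\ast BY)\tr Y^{-2}-N\tr(B^\ast BY^{-1}),\\
I_2&=\sum y_Uy_W(WY^{-1}C_UY^{-1/2},UY^{-1}C_WY^{-1/2})\\
&=(1+k^2)\tr(B^\ast BY^{-1})-2kb\tr Y^{-1},\\
I_3&=\sum y_U|\tr Y^{-1}C_U|^2\\
&=k^2(\tr Y^{-1})^2\tr(B^\ast BY)-2kb\tr Y^{-1}+\tr(B^\ast BY^{-1}).
\end{align*}
Since $kl\eta=l+\eta$, we get $I_1-I_2-l\eta I_3=G$.
\end{proof}

Put $\alpha_j:=\tr a^j$ and $\beta_j:=\tr(B^\ast Ba^j)$. As $\log\det Y=-\sum\ep^j\alpha_j/j$, the coefficients of $\ep^3$ and $\ep^4$ in (\ref{eq:exact}) are
\begin{align}
E^{(3)}={}&nl\av{\tfrac13\alpha_3-\tfrac\eta2\alpha_1\alpha_2+\tfrac{\eta^2}6\alpha_1^3}-(l-c)\av{\alpha_1b}-\tfrac12(nc-N-1)\av{\beta_1},\label{eq:E3}\\
E^{(4)}={}&nl\av{\tfrac14\alpha_4-\tfrac\eta3\alpha_1\alpha_3-\tfrac\eta8\alpha_2^2+\tfrac{\eta^2}4\alpha_1^2\alpha_2-\tfrac{\eta^3}{24}\alpha_1^4}\notag\\
&-\tfrac12\big(k^2(l-2\eta)+2(n+\eta)\big)\av{b\alpha_2}+\tfrac12k(l+\eta)\av{b\alpha_1^2}\label{eq:E4}\\
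&-k^2\eta\av{\alpha_1\beta_1}+\tfrac12(N+1+k^2+l\eta)\av{\beta_2}.\notag
\end{align}

If $X^2=1$, then
\begin{equation}\label{eq:inv}
B^\ast B=1-A^2,\qquad BB^\ast=1-D^2,\qquad DB=-BA .
\end{equation}
In this case, with $\Pi W:=\p f(W)B$, we obtain from (\ref{eq:nabla})
\begin{equation}\label{eq:hessians}
\begin{aligned}
\ddb(f^2)&=2(\Pi+fD-fA),&\Box(f^2)&=2(nf^2-b),\\
\ddb p&=2(1+DA-A^2-D^2),&\Box p&=2(N+f^2-nb).
\end{aligned}
\end{equation}
The next lemma shows that the complex structure may be kept fixed to the order we need.

\begin{lemma}\label{lem:herm}
Let $g_\ep$ be a curve of Hermitian metrics through $g_0$ whose $j$-th Taylor coefficient is a $U(k)\times U(l)$-equivariant polynomial of degree at most $j$ in $A,B,B^\ast,D$. Suppose that $\Gamma(g_\ep)=O(\ep^r)$, where either $r=2$, or $r=3$ and $X^2=1$. Then the gradient of $\Ee$ on the space of all metrics is $O(\ep^r)$ along $g_\ep$.
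\end{lemma}

\begin{proof}
The $J$-invariant part of the gradient is $O(\ep^r)$ by hypothesis. By (\ref{eq:nabla}), the $j$-th Taylor coefficient of its $(2,0)$-part is again an equivariant polynomial of degree at most $j$. Equivariance under the centre of $U(k)$ forces each monomial to contain two more factors $B^\ast$ than factors $B$. So the coefficient with $j=1$ vanishes. By the first fundamental theorem of invariant theory, the coefficient with $j=2$ is a constant linear combination of
\[
\p f(U)\p f(W)\qquad\mbox{and}\qquad\tr(B^\ast UB^\ast W).
\]

If $r=3$, this combination is divergence free by the Bianchi identity. By (\ref{eq:nabla}), (\ref{eq:sums}) and (\ref{eq:inv}), applying $\sum_U\nabla_{\bar U}$ to the two tensors gives $-\frac n2\p(f^2)-\p p$ and $-\p(f^2)-\frac n2\p p$. The forms $\p(f^2)$ and $\p p$ are linearly independent, since by Lemma \ref{lem:int} the covariance matrix of $f^2$ and $p$ is nonsingular (cf. Lemma \ref{lem:eig}(3)). As $n\neq2$, the combination is zero.
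\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:V}(1)]
The coefficient $E^{(3)}$ is an invariant cubic polynomial in $X$, hence a multiple of $\tr X^3$. We evaluate it at $X=xx^\ast-\frac1n$ for a unit vector $x$, where $\tr X^3=(n-1)(n-2)/n^2$.

Let $x_S$ be the component of $x$ in $S$. Then $t:=|x_S|^2$ has the beta distribution with parameters $k,l$, and $f=t-k/n$, $b=t(1-t)$. Hence
\[
m_2:=\av{f^2}=\frac N{n^2(n+1)},\qquad m_3:=\av{f^3}=\frac{2(l-k)m_2}{n(n+2)},
\]
and $\av b=nm_2$, $\av{fb}=\frac n2m_3$. On the line $\C x_S$, which contains the image of $B^\ast B$, the eigenvalue of $a$ is $(k-1)(\frac1n-f)$. On its complement it is $-\frac1n-kf$. Thus (\ref{eq:E3}) gives
\begin{align*}
\frac{E^{(3)}}{k-1}={}&m_2\Big(\frac{(k-2)(n+1)}3+l(1-k+c)-\frac{nc-N-1}2\Big)\\
&+nm_3\Big(\frac{l(k+c)(k^2+k-1)}2-\frac{l(k^3+(k-1)^2)}3\\
&\qquad\qquad-\frac{l(k+c)^2(k+1)}6+\frac{(l-c)(k+1)}2+\frac{nc-N-1}4\Big).
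\end{align*}
This simplifies to $E^{(3)}=m_2KL(1-c^2)/(3(n+2))$, so for all $X$
\[
E^{(3)}=\frac{mKL(1-c^2)}{3(n^2-4)}\tr X^3 .
\]
By Lemmas \ref{lem:herm} and \ref{lem:curve} with $r=2$, this is the cubic term of $\Vv$ at the projection of $\dot h_0$. In particular, the equivariant map from matrices $X$ to $\Ii$ is nonzero. It is an isomorphism by irreducibility, and we use it to regard $\Vv$ as a function of $X$.
\end{proof}

\section{The fourth order term}\label{sec:four}

In this section we assume that $X^2=1$. We first compute the amount by which $h_\ep$ fails to be Einstein at second order.

\begin{proposition}\label{prop:source}
We have $\Gamma(h_\ep)=\ep^2\Sigma+O(\ep^3)$, where
\begin{equation}\label{eq:source}
\begin{aligned}
-2\Sigma={}&-e\Pi+3kA^2-lD^2+2nkfA\\
&+\big(n(c^2+kc-1)+c\big)f^2+(1+lc-2nc)b+c-2k .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We expand the terms of (\ref{eq:grad}). The coefficient of $\ep$ in $v$ is $(k+c)f$, and the coefficients of $\ep^2$ in $v$ and $h_\ep$ are
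\begin{align*}
v_2&=-\tfrac\eta2\big(p+k(k^2-2)f^2\big),\\
h_2&=A^2+(c-k)fA+\tfrac12(c^2-kc+k\eta)f^2-\tfrac\eta2p .
\end{align*}
By (\ref{eq:T}), $P$ is the alternation $\pi(U,W)-\pi(W,U)$ of
\[
\pi(U,W)=e^{-v}\big(\p v(UY)WY+\ep WC_{UY}\big)=\ep\pi_1+\ep^2\pi_2+O(\ep^3).
\]
With $\phi:=\frac12(k\eta f^2-(\eta+c)p)$, we have
\begin{align*}
\pi_1&=WB^\ast U+c\,\p f(U)W,\\
\pi_2&=-cf\pi_1+\p\phi(U)W-(k+c)\p f(U)WA-WB^\ast UA .
\end{align*}
Write $[\pi]$ for the endomorphism obtained by applying $\sum_U\nabla_{\bar U}$ to the alternation of $\pi$. Then (\ref{eq:nabla}), (\ref{eq:sums}) and (\ref{eq:inv}) yield
\begin{align*}
[\pi_1]&=-(l-c)A-(k+c)D-ncf,\\
[f\pi_1]&=f[\pi_1]+D^2-A^2+c(b-\Pi),\\
[\p\phi(U)W]&=-\Box\phi-\ddb\phi,\\
[\p f(U)WA]&=1-nfA-DA-k\Pi,\\
[WB^\ast UA]&=k-nA^2-kDA-\Pi .
\end{align*}
The coefficient of $\ep^2$ in $e^{-v}h(\dv P)h$ is $[\pi_2]+(2A+(c-k)f)[\pi_1]$. The leading term of $T$ is $\ep$ times the alternation of $\pi_1$, so up to $O(\ep^3)$
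\begin{align*}
Q_1&=\ep^2\big(n-(k+2c)A^2-(l-2c)D^2+c^2b-(2+Nc^2)\Pi\big),\\
Q_2&=\ep^2\big(2(1+c^2)(b-\Pi)+4c(D^2-A^2)\big).
\end{align*}
We insert these expressions in (\ref{eq:grad}) and use (\ref{eq:hessians}) and $p=k-b$. The terms in $DA$ and $fD$ cancel, and the others add up to (\ref{eq:source}).
\end{proof}

In order to apply Lemma \ref{lem:hess}(2), we split $\Sigma$ into eigenforms. For $s=\pm1$ put
\begin{gather*}
A_s:=A^2+sfA-\frac{k+s}{n+s},\qquad D_s:=D^2-sfD-\frac{l+s}{n+s},\\
f_s:=\tr A_s=\tr D_s=p+sf^2-\frac{k(k+s)}{n+s}.
\end{gather*}
Let $A_s^\circ$ and $D_s^\circ$ be the trace free parts, regarded as endomorphisms of $T^{1,0}M$. They are pointwise orthogonal to each other.

\begin{lemma}\label{lem:eig}
\begin{enumerate}
\item $f_s$, $A_s$ and $D_s$ are eigensections of $\Box$ with eigenvalue $2(n+s)$, and
\[
\ddb f_s=2\Big(DA+s\Pi-A_s-D_s-\frac s{n+s}\Big).
\]
\item $\dv A_s=\frac12(k+s)\grad f_s$ and $\dv D_s=\frac12(l+s)\grad f_s$.
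\item We have
\[
\|f_s\|^2=\frac{4m(k+s)(l+s)}{(n+s)(n+3s)},\qquad
\|A_s^\circ\|^2=\frac{l(n+s)(k-s)(k+2s)}{2k(l+s)}\|f_s\|^2 ,
\]
and $\|D_s^\circ\|^2$ is obtained by interchanging $k$ and $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula for $\ddb f_s$ follows from (\ref{eq:hessians}). Its partial traces over $S^\perp$ and $S$ are $-2((l+s)A_s+f_s)$ and $-2((k+s)D_s+f_s)$. Hence $\Box f_s=2(n+s)f_s$. Since $\Box$ commutes with $\ddb$ and with partial traces, (1) follows.

By (\ref{eq:nabla}) and (\ref{eq:sums}), $\grad f_s$, $\dv A_s$ and $\dv D_s$ equal $BA+sfB$ multiplied by $2$, $k+s$ and $l+s$, respectively. This is (2).

The value of $\|f_s\|^2$ comes from Lemma \ref{lem:int}. Pairing $A_s$ with $\ddb f_s$, once by the partial trace and once by (2), gives
\[
2(l+s)\av{\tr A_s^2}+2\|f_s\|^2=(k+s)(n+s)\|f_s\|^2 .
\]
Now use $\|A_s^\circ\|^2=l(\av{\tr A_s^2}-\|f_s\|^2/k)$. The argument for $D_s$ is the same.
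\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:V}(2)]
Modulo constants, $A^2$, $fA$, $D^2$, $f^2$, $b$ and $\Pi$ are one half of the sums over $s=\pm1$ of
\[
A_s,\quad sA_s,\quad D_s,\quad sf_s,\quad -f_s,\quad s\big(\tfrac12\ddb f_s+A_s+D_s\big).
\]
So (\ref{eq:source}) reads $\Sigma=\Sigma_0+\Sigma_1+\Sigma_{-1}$, where $\Sigma_0$ is a constant and
\begin{gather*}
-4\Sigma_s=V_s-\tfrac12se\,\ddb f_s,\qquad V_s:=x_sA_s+y_sD_s+z_sf_s,\\
x_s:=k(3+2sn)-se,\qquad y_s:=-l-se,\\
z_s:=s\big(nc^2+(n+s)(c(k+s)-1)\big).
\end{gather*}
By Lemma \ref{lem:eig}, each summand satisfies the hypothesis of Lemma \ref{lem:hess}(2), with $\mu=-n$ and $\mu=n+2s$, respectively. Let $\zeta$ be the sum of the three solutions, and let $E_0$, $E_1$, $E_{-1}$ be the three values of (\ref{eq:exch}).

Let $g_\ep$ be the Hermitian metric with $Z=1-\ep a+\ep^2\zeta$. As $\Sigma+\Hh\zeta=0$, we have $\Gamma(g_\ep)=O(\ep^3)$. Since different eigenspaces are orthogonal,
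\begin{align*}
\Ee(g_\ep)&=\Ee(h_\ep)+\ep^4\av{\tr\Sigma\zeta+\tfrac12\tr\zeta\Hh\zeta}+O(\ep^5)\\
&=\Ee(g_0)+\ep^4\big(E^{(4)}+E_0+E_1+E_{-1}\big)+O(\ep^5).
\end{align*}
Here we used $\tr X^3=0$. By Lemmas \ref{lem:herm} and \ref{lem:curve} with $r=3$, we have $\Ee(g_\ep)-\Ee(g_0)=\Vv(\ep X+R)+O(\ep^6)$ for some trace free $R=O(\ep^2)$. Moreover,
\begin{equation}\label{eq:cube}
\tr(\ep X+R)^3=\ep^3\tr X+3\ep^2\tr R+O(\ep^5)=O(\ep^5).
\end{equation}
Therefore,
\begin{equation}\label{eq:sum}
\Vv_4(X)=E^{(4)}+E_0+E_1+E_{-1}.
\end{equation}

We now evaluate the summands. By (\ref{eq:source}) and Lemma \ref{lem:int}, $\av{\tr\Sigma}=\frac12nm(1-c^2)$. Hence
\begin{equation}\label{eq:E0}
E_0=\frac{n(N-1)m^2(1-c^2)^2}{8N}.
\end{equation}
Next, $\tr V_s=\tau_sf_s$ with $\tau_s:=lx_s+ky_s+Nz_s$. By Lemma \ref{lem:eig}(2), $\dv V_s=(\tau_s-\theta_s)\grad f_s$, where
\[
\theta_s=\tau_s-\tfrac12(k+s)x_s-\tfrac12(l+s)y_s-z_s=\tfrac12s(n+2s)(e+1-sn).
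\]
The term $-\frac12se\,\ddb f_s$ has trace $r_sf_s$ and divergence $r_s\grad f_s$, with $r_s:=se(n+s)$. So (\ref{eq:exch}) gives
\[
32(n+2s)E_s=\|V_s\|^2+\Big(\frac{2(n+s)}{n+2s}\theta_s^2-2r_s\theta_s-\tau_s^2\Big)\|f_s\|^2 .
\]
With Lemma \ref{lem:eig}(3), this becomes
\begin{equation}\label{eq:Es}
\begin{aligned}
E_s={}&\frac{m(k+s)(l+s)}{16(n+2s)(n+3s)}\bigg(\frac{l(k-s)(k+2s)}{k(l+s)}x_s^2+\frac{k(l-s)(l+2s)}{l(k+s)}y_s^2\\
&\qquad\qquad-\frac{2(N-1)}{N(n+s)}\tau_s^2+(n+2s)\big((n-s)^2-e^2\big)\bigg).
\end{aligned}
\end{equation}
Finally, $E^{(4)}$ is given by (\ref{eq:E4}) and Lemma \ref{lem:alpha}. All four terms of (\ref{eq:sum}) are now explicit rational functions of $k$ and $l$. Bringing them to a common denominator gives the formula in (\ref{eq:V4}).

It remains to check the sign. Since $e\ge1$ and $c^2\le\frac14$,
\[
2-4c^2-\frac{5(1-c^2)^2}{e+3}\ \ge\ \frac34-\frac32c^2-\frac54c^4\ \ge\ \frac{19}{64}.\qedhere
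\]
\end{proof}

For instance, for $k=l=2$ the terms of (\ref{eq:sum}) are $m$ times $-\frac{51}7$, $\frac1{10}$, $\frac{153}{20}$ and $\frac12$, with sum $\frac{27}{28}m$. There is also a useful check on the computation. The family $h_\ep$ treats $S$ and $S^\perp$ differently, and $E^{(4)}$ and $E_{\pm1}$ are not symmetric in $k$ and $l$. The total (\ref{eq:V4}) is symmetric, as it must be.

\section{Rigidity of the symmetric metric}\label{sec:rigid}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
For $k=1$ and $k=n-1$ there are no infinitesimal deformations, by (\ref{eq:list}). Let $2\le k\le n-2$. By Section \ref{subs:red}, it suffices to show that $0$ is an isolated critical point of $\Vv$.

Let $X\ne0$ be a small critical point, and put $t^2:=\frac1n\tr X^2$ with $t>0$. The coefficient $C$ of $\tr X^3$ in Theorem \ref{thm:V}(1) is nonzero, and the gradient of $\tr X^3$ on trace free matrices is $3(X^2-t^2)$. Hence $X^2=t^2+O(t^3)$, so every eigenvalue of $X$ is $\pm t+O(t^2)$. As $\tr X=0$, both signs occur equally often. Thus $n$ is even, and
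\[
X=tX_0+O(t^2)\qquad\mbox{with}\qquad X_0^2=1,\quad\tr X_0=0 .
\]
As in (\ref{eq:cube}), $\tr X^3=O(t^5)$. Euler's identity now yields
\[
0=d\Vv_X(X)=3C\tr X^3+4\Vv_4(X)+O(t^5)=4t^4\Vv_4(X_0)+O(t^5).
\]
By Theorem \ref{thm:V}(2), $\Vv_4(X_0)$ is a positive constant depending only on $k$ and $n$. This is impossible for small $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
The Grassmannians are the only spaces of equal rank in (\ref{eq:list}). The spaces outside this list have no infinitesimal Einstein deformations and are therefore rigid.
\end{proof}

\section{Appendix}

Here we evaluate the integrals used in Section \ref{sec:four}. Let $X^2=1$, and put
\[
b_j:=\tr(B^\ast BA^j),\qquad w:=\frac{(N-2)m}{n^2-9}.
\]
By (\ref{eq:inv}), $\tr A^2=k-b$, $\tr A^3=f-b_1$ and $\tr A^4=k-b-b_2$.

\begin{lemma}\label{lem:int}
We have
\begin{gather*}
\av{f^2}=m,\qquad\av b=nm,\qquad\av{f^4}=3w,\qquad\av{f^2b}=\av{b_2}=nw,\\
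\av{fb_1}=m-3w,\qquad\av{b^2}=(n^2-6)w+2m .
\end{gather*}
\end{lemma}

\begin{proof}
For a $(1,0)$-vector field $\xi$, the function $\sum_U(\nabla_U\xi,U)$ has mean zero. By (\ref{eq:nabla}) and (\ref{eq:sums}), for $\xi=B$, $BA$ and $BA^2$ this function equals
\[
-nf,\qquad nb-N-f^2,\qquad 2fb-nf+nb_1 .
\]
Moreover, $\nabla_Bf=b$, $\nabla_{BA^j}f=b_j$, $\nabla_Bb=-2b_1$ and $\nabla_Bb_1=b-3b_2$.

The fields $fB$ and $BA$ give $\av b=n\av{f^2}$ and $n\av b=N+\av{f^2}$, hence the first two values. The fields $f^3B$, $fbB$, $b_1B$, $f^2BA$ and $fBA^2$ give
\begin{gather*}
n\av{f^4}=3\av{f^2b},\qquad n\av{f^2b}=\av{b^2}-2\av{fb_1},\qquad n\av{fb_1}=nm-3\av{b_2},\\
n\av{f^2b}+2\av{fb_1}=Nm+\av{f^4},\qquad 2\av{f^2b}+n\av{fb_1}+\av{b_2}=nm .
\end{gather*}
Since $n\ge4$, this linear system has a unique solution, which is the stated one.
\end{proof}

\begin{lemma}\label{lem:alpha}
The mean values in (\ref{eq:E4}) are
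\begin{align*}
\av{\alpha_4}&=k+(6k^3-n)m+(3k^5-12k^3-6k^2n-12k-n)w,\\
\av{\alpha_1\alpha_3}&=3K\big(k^2m+(k^4-3k^2-kn-1)w\big),\\
\av{\alpha_2^2}&=k^2+2(k^4-2k^2-kn+1)m\\
&\qquad+\big(3k^2(k^2-2)^2-2kn(k^2-2)+n^2-6\big)w,\\
\av{\alpha_1^2\alpha_2}&=K^2\big(km+(3k^3-6k-n)w\big),\\
\av{\alpha_1^4}&=3K^4w,\\
\av{b\alpha_2}&=(kn-2)m+\big(kn(k^2-2)-n^2+6\big)w,\\
\av{b\alpha_1^2}&=K^2nw,\\
\av{\alpha_1\beta_1}&=K\big((kn+3)w-m\big),\\
\av{\beta_2}&=(k^2n+6k+n)w-2km .
\end{align*}
\end{lemma}

\begin{proof}
Expanding the powers of $a=A-kf$ gives
\begin{align*}
\alpha_1&=-Kf,\qquad\alpha_2=k-b+k(k^2-2)f^2,\\
\alpha_3&=(1-3k^2)f-b_1+3kfb+k^2(3-k^2)f^3,\\
\alpha_4&=k-b-b_2-4kf(f-b_1)+6k^2f^2(k-b)+k^3(k^2-4)f^4,\\
\beta_1&=b_1-kfb,\qquad\beta_2=b_2-2kfb_1+k^2f^2b .
\end{align*}
Now apply Lemma \ref{lem:int}.
\end{proof}

\end{document}
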